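\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\diam}{\operatorname{diam}}

\title{Indecomposable Stable Sets for\\ Infinitely Renormalizable H\'enon Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article shows that the stable set of a point in the Cantor attractor of a strongly dissipative, infinitely period-doubling renormalizable H\'enon-like map need not be a curve. For a residual set of points, it contains arbitrarily small indecomposable continua through the point. This answers a question of Lyubich and Martens in the negative, for every non-degenerate map in the class.

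On the other hand, the stable set is a real analytic curve at each point whose orbit approaches the tip at an exponential rate slower than $b^{k/2}$, where $b$ is the average Jacobian. The exponent $1/2$ is optimal, and the remaining points form a set of Hausdorff dimension zero. The proofs carry Ou's closest approach and bad region over from open sets to curves.
\end{abstract}

\section{Introduction}

Our subject is the shape of stable sets at the accumulation of period doubling in dimension two. We work with H\'enon-like maps
\[
F(x,y)=(f(x)-\epsilon(x,y),\,x),
\]
where $f$ is unimodal. Throughout, $F$ is real analytic, strongly dissipative ($\epsilon$ is small), non-degenerate ($\partial_y\epsilon$ does not vanish), and infinitely period-doubling renormalizable. The classical H\'enon family contains such a map for each small positive Jacobian \cite{GST,CLM}.

Such a map acts as the dyadic adding machine on a Cantor attractor $\cO$. A distinguished point $\tau\in\cO$, the \emph{tip}, takes the place of the critical value. The attractor carries a unique invariant probability measure $\mu$, and $b=\exp\int\log|\det DF|\,d\mu\in(0,1)$ is the \emph{average Jacobian} \cite{CLM}.

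Every orbit that stays in the domain converges to a periodic orbit or to $\cO$ \cite{GST,LM}. Orbits of the first kind fill the stable manifolds of the saddles. These are analytic curves, and Ou \cite{Ou} proved that their union is dense. Orbits of the second kind fill the \emph{stable sets}
\[
W^s(z)=\{\zeta:\ |F^k(\zeta)-F^k(z)|\to0\},\qquad z\in\cO .
\]
Among the open problems of \cite{LM}, Lyubich and Martens ask whether $W^s(z)$ is a smooth curve for a given $z\in\cO$. Already for a unimodal map, distinct orbits merge and the stable set has many components. So the substance of the question is the component through $z$. We say that $W^s(z)$ \emph{is a curve at $z$} if, in some neighborhood of $z$, the component of $W^s(z)$ containing $z$ is a real analytic arc with $z$ in its interior.

The known results give curves. For a degenerate map $(f(x),x)$, the components are vertical segments. The tip has a smooth stable manifold \cite{LM}, and by Pesin theory so does $\mu$-almost every point. Crovisier and Pujals \cite{CP} use such manifolds to reduce dissipative surface dynamics to dimension one. Crovisier, Lyubich, Pujals, and Yang \cite{CLPY,Y} describe the local geometry of the stable manifolds that exist, in a class which also contains non-perturbative maps. However, $\cO$ has no continuous invariant line field \cite{CLM}, and Pesin theory does not reach all of its points. To our knowledge, no stable set was known that fails to be a curve.

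A continuum is \emph{indecomposable} if it has more than one point and is not the union of two proper subcontinua. Such a continuum cannot be covered by countably many arcs. The main result is Theorem \ref{thm:wild}, which reads as follows.

\begin{theoremA}
For $z$ in a residual subset of $\cO$, every neighborhood of $z$ contains an indecomposable continuum $X$ with $z\in X\subset W^s(z)$.
\end{theoremA}

To locate the points where this can happen, define the \emph{approach exponent}
\[
\omega(z)=\limsup_{k\to\infty}\frac{\log|F^k(z)-\tau|}{k\log b}\in[0,\infty].
\]

\begin{theoremB}
If $\omega(z)<1/2$, then $W^s(z)$ is a curve at $z$. The set $\{\omega\ge1/2\}$ has Hausdorff dimension zero. It contains a point $z$ with $\omega(z)=1/2$ at which $W^s(z)$ is not a curve.
\end{theoremB}

Thus measure and category give opposite answers to the question, and they do so for every value of $b$.

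The method comes from Ou's proof that $F$ has no wandering domain \cite{Ou}. He follows a set through deeper and deeper renormalization levels (the \emph{closest approach}). At each level he isolates a \emph{bad region}, in which the preimage of a vertical line is an arch. The Jacobian bounds the thickness of an open set from below, and he deduces that an open set enters the bad region only finitely often. A curve has no thickness, so it may enter infinitely often. We keep the bookkeeping by the Jacobian, but apply it to the \emph{height} of a stable curve. If the heights stay small, the top of an arch is never seen, and this gives Theorem B. Otherwise the curve can be folded in two, and infinitely many folds give Theorem A.

The main difficulty is to put each turning point at the end of the previous arc. The depth of a return moves the turning point only by powers of a universal constant. The remaining factor is a power of $b$, which is given to us. A resonance of the same kind is behind the restriction to almost every $b$ in the theorem of Hazard, Lyubich, and Martens on unbounded geometry \cite{HLM}. We overcome it by varying the number of iterates before the return. Accurately placed quadratic folds were used earlier by Barge and Diamond \cite{BD} to find complicated continua in the closure of an unstable manifold. They assume a homoclinic tangency and a non-resonance condition on the eigenvalues. Neither is assumed here.

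\subsection*{Outline of the article}

Chapters \ref{sec:not}--\ref{sec:henon} are preparatory. The new ingredient there is Lemma \ref{lem:phase}, a density statement about the Feigenbaum map that will place the turning points. Chapter \ref{sec:closest} recalls the closest approach and estimates one step of it. Chapter \ref{sec:height} composes these estimates and proves the first two assertions of Theorem B. Chapter \ref{sec:bad} constructs the folds and proves Theorem A. Its last section, which is starred, proves the last assertion of Theorem B and is used nowhere else.

\section{Notations}\label{sec:not}

We use the maximum norm on $\R^2$ and $\mathbb C^2$, and write $\Jac=\det D$. The notation $A\asymp B$ means that $|A/B|$ is bounded and bounded away from zero. Constants may depend on $F$, but never on the renormalization level. The group of dyadic integers is $\Z_2$.

A continuous map $\pi:[0,1]\to[0,1]$ is \emph{two-pass} if $\pi(0)=0$ and $\pi([0,s])=\pi([s,1])=[0,1]$ for some $s$. The next lemma combines the Anderson--Choquet embedding argument with the usual test for indecomposability; see \cite[Chapter II]{N}.

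\begin{lemma}\label{lem:cont}
For $i\ge1$, let $\alpha_i:[0,1]\to\R^2$ be embeddings and let $\pi_i$ be two-pass maps with $|\alpha_{i+1}-\alpha_i\circ\pi_i|\le\delta_i$. There are numbers $d_i>0$, depending only on $\alpha_i$ and $\pi_1,\dots,\pi_{i-1}$, with the following property. If $\delta_i\le d_i$ and $\delta_{i+1}\le\delta_i/2$ for all $i$, then there is an indecomposable continuum $X$ within Hausdorff distance $2\delta_i$ of each $\alpha_i$. The point $\lim\alpha_i(0)$ belongs to $X$ and is not an interior point of any arc in $X$.
\end{lemma}

\begin{proof}
Consider the pairs $(s,s')$ whose images under the identity, or under some $\pi_l\circ\dots\circ\pi_{i-1}$ with $l<i$, are at least $1/i$ apart. They form a compact set that misses the diagonal. Let $5d_i$ be the minimum of $|\alpha_i(s)-\alpha_i(s')|$ on it.

On the inverse limit $L=\{(s_i):\pi_i(s_{i+1})=s_i\}$, the maps $\alpha_i(s_i)$ converge uniformly to a map $h$, with error at most $2\delta_i$. By the choice of $d_i$, the map $h$ is injective. Put $X=h(L)$.

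Suppose that $L=A\cup B$ for two subcontinua. Their projections $A_{i+1},B_{i+1}$ are intervals covering $[0,1]$, so one of them contains one of the two passes of $\pi_i$. Hence $A_i$ or $B_i$ is $[0,1]$. One alternative occurs for infinitely many $i$, so $A=L$ or $B=L$.

Finally, subcontinua containing $(0,0,\dots)$ project to intervals containing $0$. So of any two such subcontinua, one contains the other. This excludes the two halves of an arc.
\end{proof}

\section{Unimodal Maps}

\subsection{The fixed point of renormalization}

We normalize the Feigenbaum map to have critical point $0$ and critical value $1$. The following facts are classical; see \cite{La,EL}, \cite[Section 3.2]{Ou}, and \cite{dMvS}.

\begin{proposition}
Let $\lambda=2.5029\dots$ and $\sigma=-1/\lambda$. There is an even function $g$, real analytic near $[-1,1]$, with $g(0)=1$ and
\begin{equation}\label{eq:fe}
g(g(\sigma x))=\sigma g(x).
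\end{equation}
It has the following properties.
\begin{enumerate}
\item $g$ is concave on $[-1,1]$, $g''(0)<0$, and $g'(1)=-\lambda$.
\item $g$ has a fixed point $p\in(|\sigma|,1)$, and $|g'|>1$ on $[p,1]$.
\item $g$ has no wandering intervals, its periodic orbits are repelling, and its preperiodic points are dense.
\item The map $k\mapsto g^k(0)$ extends to an embedding $k\mapsto c_k$ of $\Z_2$ in $[\sigma,1]$, with $g(c_k)=c_{k+1}$.
\end{enumerate}
\end{proposition}

By \eqref{eq:fe}, $c_{2k}=\sigma c_k$. In particular $c_1=1$, $c_2=\sigma$, and $c_k>0$ for odd $k$.

Let $\psi(x)=g^{-1}(\sigma x)$, with the positive branch of $g^{-1}$. Fix $\eta>0$ so small that the interval $J=[-1-\eta,1+\eta]$ satisfies
\[
g(J)\subset\operatorname{int}J,\qquad \sigma J\subset(-p,p),\qquad \psi(J)\subset(p,1+\eta),\qquad |g'|>1\text{ on }\psi(J).
\]
Then $0<\psi'<1/\lambda$ on $J$, $\psi(1)=1$, and $\psi'(1)=\sigma^2$. Moreover, $\psi(g(y))=g(\sigma y)$ by \eqref{eq:fe}. Therefore the Koenigs linearizer $v$ of $\psi$, suitably normalized, is an analytic diffeomorphism on $J$ with
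\begin{equation}\label{eq:v}
v\circ\psi=\sigma^2v,\qquad v(g(y))=y^2 .
\end{equation}
In particular, $v(1)=0$ and $v(\sigma)=1$. The function
\[
w(x,y)=v(x)-y^2
\]
vanishes exactly on the parabola-like curve $x=g(y)$.

\subsection{Derivatives along the backward critical orbit}

Put $D(0)=1$ and $D(K)=\prod_{j=1}^Kg'(c_{-j})=(g^K)'(c_{-K})\ne0$.

\begin{lemma}\label{lem:phase}
Given $q\ge1$ and a neighborhood $\mathcal V$ of $1$ in $\R$, there is $\overline K$ with the following property. For all nonzero reals $A$ and $B$, there are $m\in\Z$ and $1\le K\le\overline K$ such that
\[
K\equiv-2\pmod{2^q}\qquad\text{and}\qquad \sigma^{2m}B^KD(K)/A\in\mathcal V .
\]
\end{lemma}

\begin{proof}
We work in the compact group $\mathbb G=\R^\times/\sigma^{2\Z}$, which consists of two circles. Fix $\beta\in\mathbb G$, and let $\mathcal D$ be the closure of $\{\beta^KD(K):K\ge1,\ K\equiv-2\bmod 2^q\}$. It is enough to show that $\mathcal D=\mathbb G$. The bound $\overline K$ then follows from the compactness of the space $\mathbb G^2$ of pairs $(A,B)$.

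The set $H=\{h:h\mathcal D\subset\mathcal D\}$ is a closed subsemigroup of a compact group, hence a subgroup. Differentiating $g^{2l}(\sigma x)=\sigma g^l(x)$ at $c_{-l}$ gives $D(2l)=D(l)$. Thus
\begin{equation}\label{eq:mult}
D(K+2^il)=D(l)\prod_{j=1}^Kg'(c_{-j-2^il})\longrightarrow D(l)D(K)\qquad(i\to\infty).
\end{equation}
Let $\beta_\infty$ be a limit point of the sequence $\beta^{2^i}$. By \eqref{eq:mult}, $\beta_\infty^lD(l)\in H$ for all $l\ge1$. The cases $l=1,2$ give $\beta_\infty\in H$, because $D(2)=D(1)$. So every $D(l)$ belongs to $H$.

Consequently, $g'(c_{-1-2^i})=D(1+2^i)/D(1)\in H$. Since $g$ is concave and analytic, $g'$ is injective. So these numbers are distinct, and they converge to $g'(c_{-1})\neq 0$. Hence $H$ is not discrete, and it contains the identity component of $\mathbb G$. It also contains the negative number $D(1)$. Therefore $H=\mathbb G$ and $\mathcal D=\mathbb G$.
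\end{proof}

\section{H\'enon-like Maps}\label{sec:henon}

\subsection{The renormalization sequence}

Let $Q=J\times J$. We use the following results from \cite[Theorems 3.5 and 4.1, Lemma 7.4]{CLM}, on the larger domain of \cite{LM} and \cite[Chapter 4]{Ou}. They are restated after a fixed affine change of coordinates. The map $\Psi_n$ is the inverse of the rescaling $\phi_n$ in \cite{Ou}.

\begin{proposition}\label{prop:ren}
There are $\rho<1$ and a complex neighborhood of $Q$ on which the following hold for all large $n$.
\begin{enumerate}
\item The $n$-th renormalization is a holomorphic map $F_n(x,y)=(h_n(x,y),x)$ with $h_n(x,y)=g(x)+O(\rho^n)$.
\item $F_n^2\circ\Psi_n=\Psi_n\circ F_{n+1}$, where $\Psi_n(x,y)=(\psi_n(x,y),s_n(y))$, the map $s_n$ is affine, and $h_n\circ\Psi_n(x,y)=s_n(x)$.
\item $s_n(y)=\sigma y+O(\rho^n)$ and $\psi_n(x,y)=\psi(x)+O(\rho^n)$.
\end{enumerate}
\end{proposition}

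Since $F$ is non-degenerate, $\Jac F_n=-\partial_yh_n$ does not vanish on $Q$, and $F_n$ is injective there. Put
\[
\Psi_n^0=\Psi_n,\qquad \Psi_n^1=F_n\circ\Psi_n=(s_n(x),\psi_n(x,y)),\qquad \Phi_n^m=\Psi_n\circ\dots\circ\Psi_{n+m-1}.
\]
The last map has the form $\Phi_n^m(x,y)=(\chi_n^m(x,y),S_n^m(y))$, with $S_n^m$ affine. For large $n$ we have $F_n(Q)\subset Q$ and $\Psi_n^\nu(Q)\subset\operatorname{int}Q$. On a small convex complex neighborhood $Q_{\mathbb C}$ of $Q$ we also have
\begin{equation}\label{eq:contr}
\|D\Psi_n^\nu\|\le\lambda^{-1}(1+O(\rho^n))\le0.45,\qquad \Psi_n^\nu(Q_{\mathbb C})\subset Q_{\mathbb C}.
\end{equation}

The attractor of $F$ is a union of $2^n$ diffeomorphic copies of the attractor $\cO_n$ of $F_n$, and $F$ is a local diffeomorphism near it. Passing from $F$ to $F_n$ replaces $b$ by $b^{2^n}$ and divides time by $2^n$, so $\omega$ is unchanged. Hence it suffices to prove the theorems for a deep renormalization. \emph{We assume from now on that $F=F_0$, that the statements above hold for all $n\ge0$, and that the error terms $O(\rho^n)$ are small.}

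\subsection{Pieces}

If $0\le k<2^m$ has binary digits $k_0,\dots,k_{m-1}$, then
\[
F_n^k\circ\Phi_n^m=\Psi_n^{k_0}\circ\dots\circ\Psi_{n+m-1}^{k_{m-1}}.
\]
The image of $Q$ under this map is the \emph{piece} of depth $m$ and index $k$. By \eqref{eq:contr}, its diameter is $O(\lambda^{-m})$. The pieces of one depth are disjoint, and $F_n$ maps each into the next one, cyclically. They nest down to $\cO_n$ and contain it in their interiors.

Thus the points of $\cO_n$ are indexed by $k\in\Z_2$, the map $F_n$ adds $1$, and the tip $\tau_n$ has index $0$. As $n\to\infty$, the point of index $k$ converges to $(c_{k+1},c_k)$, uniformly in $k$.

\begin{lemma}\label{lem:jac}
Put $\varepsilon_n=b^{2^n}$. On $Q_{\mathbb C}$, uniformly in $m$, we have
\begin{gather}
(S_n^m)'=\sigma^m(1+O(\rho^n)),\qquad \partial_x(v\circ\chi_n^m)=\sigma^{2m}v'(x)(1+O(\rho^n)),\label{eq:scale}\\
-\partial_yh_n(x,y)=\varepsilon_n\frac{v'(x)}{v'(g(x))}(1+O(\rho^n)).\label{eq:jac}
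\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:v}, $\partial_x(v\circ\psi_n)=\sigma^2v'(x)\Lambda_n$ with $\Lambda_n=1+O(\rho^n)$. The chain rule gives \eqref{eq:scale}.

On the real square, \eqref{eq:jac} is the universality theorem \cite[Theorem 7.9]{CLM}. We derive the complex version. With respect to the form $v'(x)\,dx\wedge dy$, the Jacobian of $\Psi_n$ is $s_n'\sigma^2\Lambda_n$. Let $\mathcal J_n$ be the Jacobian of $F_n$ with respect to this form. Then
\[
\mathcal J_{n+1}=(\mathcal J_n\circ\Psi_n^0)\,(\mathcal J_n\circ\Psi_n^1)\,\Lambda_n/(\Lambda_n\circ F_{n+1}).
\]
Shrink $Q_{\mathbb C}$ so that $\mathcal J_0$ has no zero there. Then no $\mathcal J_n$ has a zero, and $\mathcal J_n>0$ on $Q$ for $n\ge1$. By \eqref{eq:contr},
\[
\|D\log\mathcal J_{n+1}\|\le0.9\,\|D\log\mathcal J_n\|+O(\rho^n).
\]
After increasing $\rho$, we obtain $\log\mathcal J_n=l_n+O(\rho^n)$ for real constants $l_n$ with $l_{n+1}=2l_n+O(\rho^n)$. Hence $l_n=2^nl+O(\rho^n)$ for some $l$, and the cited theorem identifies $l$ with $\log b$.
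\end{proof}

By Cauchy's estimates, the logarithms of $\partial_x\chi_n^m$ and $\partial_yh_n$ are uniformly Lipschitz on a smaller complex neighborhood of $Q$. Note also that
\begin{equation}\label{eq:dist}
|z-\tau|\asymp\lambda^{-j}\quad\text{if the index of $z\in\cO$ is $2^j$ times an odd number.}
\end{equation}
The upper bound comes from the diameter of a piece. The lower bound follows from \eqref{eq:scale}, since $y>p$ on $\Psi_j^1(Q)$ while $\tau_j$ is close to $(1,0)$.

\subsection{Barriers}

A \emph{barrier} of $F_n$ is a continuous graph $\{(\varphi(y),y):y\in J\}\subset Q$ all of whose points converge to a periodic orbit. A barrier is disjoint from the stable set of every point of $\cO_n$.

\begin{lemma}\label{lem:barrier}
Given $\delta>0$, the following holds for all large $n$. For every interval $I\subset J$ of length $\delta$, the rectangle $I\times J$ contains a barrier of $F_n$.
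\end{lemma}

\begin{proof}
Choose a finite $\delta/3$-dense set of preperiodic points of $g$ in $\operatorname{int}J$. Let $x_0$ be one of them, with $x_1=g^k(x_0)$ periodic. The critical point is not preperiodic, so $(g^k)'(x_0)\ne0$. The segment $\{x_1\}\times J$ is a local stable manifold of a saddle of the map $(g(x),x)$. By the stable manifold theorem, which holds for non-invertible maps, $F_n$ has a stable manifold that contains a graph $C^1$-close to this segment (compare \cite[Section 3]{LM}). By the implicit function theorem, its preimage under $F_n^k$ contains a graph close to $\{x_0\}\times J$.
\end{proof}

\section{Closest Approach}\label{sec:closest}

We apply the construction of \cite[Chapter 6]{Ou} to a single point.

\begin{definition}[Closest approach]
Let $z\in\cO$ be a point whose forward orbit does not contain $\tau$. There are unique levels $n_0<n_1<\cdots$ and points $z_i\in\cO_{n_i}\cap\Psi^1_{n_i}(Q)$ such that
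\[
z=\Phi_0^{n_0}(z_0),\qquad F_{n_i}(z_i)=\Phi_{n_i}^{j_i}(z_{i+1}),\qquad j_i=n_{i+1}-n_i .
\]
The sequence $(z_i)$ is the \emph{closest approach} of $z$. We write $z_i=\Psi^1_{n_i}(u_i)$ and $T_i=\sum_{l<i}2^{n_l}$.
\end{definition}

We have $F^{T_i}(z)=\Phi_0^{n_i}(z_i)$ and $2^{n_i}\le T_{i+1}<2^{n_i+1}$. Between the times $T_i$ and $T_{i+1}$, the index of $F^k(z)$ is not divisible by $2^{n_i}$. So \eqref{eq:dist} gives
\begin{equation}\label{eq:omega}
\omega(z)=\frac{\log\lambda}{\log(1/b)}\limsup_{i\to\infty}\frac{n_i}{T_i}.
\end{equation}

Stable curves are pulled back along the closest approach by maps of the form $G=F_n^{-1}\circ\Phi_n^j$. Although $F_n^{-1}$ is strongly expanding, $G$ is a contraction along the attractor, because
\begin{equation}\label{eq:G}
G\circ F_{n+j}=\Psi_n^1\circ\dots\circ\Psi^1_{n+j-1}.
\end{equation}
In particular, $G(\Psi^1_{n+j}(u))=\Psi^1_n(u')$, where $u\mapsto u'$ is a self-map of $Q$ with Lipschitz constant at most $1/2$. The next lemma describes $G$ near these points.

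\begin{lemma}[One step]\label{lem:step}
Let $n\ge0$, $j\ge1$, $u\in Q$, and $\zeta=\Psi^1_{n+j}(u)$. There are real numbers $a$ and $\kappa$, with $|a|\le1$ and $\kappa\asymp\lambda^{-2j}/\varepsilon_n$, for which the following holds. The map $G$ extends holomorphically to the points $\zeta+\Delta$ with $(1+|\kappa|)|\Delta|\le c$, and
\[
G(\zeta+\Delta)=G(\zeta)+\bigl(0,\kappa(\Delta_y+a\Delta_x)\bigr)+O\bigl(\lambda^{-j}|\Delta|+|\kappa|(1+|\kappa|)|\Delta|^2\bigr).
\]
The constants, including $c>0$, are uniform, and $\log|\kappa|$ is a uniformly Lipschitz function of $u$.
\end{lemma}

\begin{proof}
Write $\Phi_n^j=(\chi,S)$, $\Psi^0_{n+j}(u)=(y_0,y_1)$, and $\zeta+\Delta=(x,y)$. Then $\zeta=(h_{n+j}(y_0,y_1),y_0)$. We compare $(x,y)$ with the point $(\hat x,y)=F_{n+j}(y,y_1)$. By \eqref{eq:G} and \eqref{eq:contr},
\[
G(\hat x,y)=(S(y),\hat Y)=G(\zeta)+O(\lambda^{-j}|\Delta|).
\]
The point $G(x,y)=(S(y),Y)$ is determined by
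\begin{equation}\label{eq:impl}
h_n(S(y),Y)-h_n(S(y),\hat Y)=\chi(x,y)-\chi(\hat x,y).
\end{equation}
The right side equals $\partial_x\chi(\zeta)(x-\hat x)(1+O(|\Delta|))$. For $Y$ near $\hat Y$, the left side equals
\[
\partial_yh_n(G(\zeta))\,(Y-\hat Y)\,\bigl(1+O(|\Delta|+|Y-\hat Y|)\bigr).
\]
Let $P=\partial_x\chi(\zeta)/\partial_yh_n(G(\zeta))$, so that $P\asymp\lambda^{-2j}/\varepsilon_n$ by Lemma \ref{lem:jac}. If $(1+|P|)|\Delta|$ is small, then \eqref{eq:impl} has a unique solution near $\hat Y$. It is holomorphic in $\Delta$, and
\[
Y-\hat Y=P(x-\hat x)\bigl(1+O((1+|P|)|\Delta|)\bigr).
\]
Finally, $x-\hat x=\Delta_x-A\Delta_y+O(|\Delta|^2)$, where $A=\partial_xh_{n+j}(y_0,y_1)$ is bounded and $|A|>1$. Put $\kappa=-PA$ and $a=-1/A$. Each of the three factors of $\kappa$ has a uniformly Lipschitz logarithm.
\end{proof}

\begin{remark}
A step divides the height of a vertical segment by $|\kappa|$. The bad region of \cite{Ou} consists of the points within $O(\sqrt{\varepsilon_n})$ of the critical line, up to a factor that is exponential in $n$. It corresponds to the steps with $\lambda^{-2j}\lesssim\varepsilon_n$, which are the steps that fail to shrink the height strongly.
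\end{remark}

\section{Slow Approach and the Height Argument}\label{sec:height}

Consider a closest approach, or a tail of one, indexed from $0$. Let $G_i=F_{n_i}^{-1}\circ\Phi_{n_i}^{j_i}$ and $\Theta_i=G_0\circ\dots\circ G_{i-1}$. Let $\kappa_i$ be the number in Lemma \ref{lem:step} for $G_i$ at $z_{i+1}$. Given a real number $r_0\ne0$, define the (signed) \emph{heights} by $r_{i+1}=r_i/\kappa_i$, and put
\[
e_i=\varepsilon_{n_i}\lambda^{j_i}+|r_i|+|r_{i+1}|.
\]

The next proposition builds a stable curve when the $e_i$ have a small sum. It also shows that all vertical segments of the right height pull back to nearly the same curve. This uniformity will be needed for the folds.

\begin{proposition}[Height argument]\label{prop:height}
There are $E,C>0$ with the following property. If $\sum e_i\le E$, then there is a real analytic curve $\gamma:[-2,2]\to Q$ with $\gamma(0)=z_0$ such that:
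\begin{enumerate}
\item $\gamma$ is within $|r_0|/100$ of $t\mapsto z_0+r_0(0,t)$ in the $C^1$ norm, and the diameter of $F_{n_0}^k(\gamma)$ tends to $0$.
\item There are continuous functions $\hat r_i$ on $Q$, with $\hat r_i/r_i>0$ and $|\log(\hat r_i(u)/r_i)|\le C|u-u_i|$, for which the following holds. Let $\delta>0$ be small and let $i$ be large depending on $\delta$. For all $u\in Q$, $|\xi|\le\delta$, and $|t|\le2$, the map $\Theta_i$ is defined near the point
\[
\Psi^1_{n_i}(u)+\hat r_i(u)\,(\xi,t)
\]
and sends it to within $C\delta|r_0|$ of $\gamma(t)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $i$ and $u$. Put $\hat z_i=\Psi^1_{n_i}(u)$ and $\hat z_l=G_l(\hat z_{l+1})=\Psi^1_{n_l}(\hat u_l)$ for $l<i$. Then $|\hat u_l-u_l|\le2^{l-i}|u-u_i|$. Define heights $\hat r_l$ along this sequence in the same way, starting from $\hat r_0=r_0$. By the last assertion of Lemma \ref{lem:step},
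\begin{equation}\label{eq:rhat}
|\log(\hat r_l/r_l)|\le C\,2^{l-i}|u-u_i|\qquad(l\le i).
\end{equation}
The case $l=i$ defines $\hat r_i(u)$.

Consider the normalized maps $H_l(\zeta)=(G_l(\hat z_{l+1}+\hat r_{l+1}\zeta)-\hat z_l)/\hat r_l$. If $E$ is small, Lemma \ref{lem:step} shows that they are holomorphic for $|\zeta|\le5$, with
\[
H_l(\xi,t)=(0,t+a_l\xi)+O(e_l),\qquad |a_l|\le1 .
\]
By downward induction on $l$, for complex $|\xi|\le1/2$ and $|t|\le4$ we get
\begin{equation}\label{eq:comp}
H_l\circ\dots\circ H_{i-1}(\xi,t)=(0,t)+O\Bigl(|\xi|+\sum_{k\ge l}e_k\Bigr).
\end{equation}

First take $u=u_i$, so that $\hat z_l=z_l$, and write $\mathcal H_l=H_0\circ\dots\circ H_{l-1}$. These maps are uniformly bounded by \eqref{eq:comp}. So they are uniformly Lipschitz on $\{|\xi|\le1/4,\ |t|\le7/2\}$. Applying $\mathcal H_l$ to \eqref{eq:comp}, we see that $\mathcal H_i(0,t)$ is uniformly Cauchy for $|t|\le3$. Let $\gamma(t)=z_0+r_0\lim\mathcal H_i(0,t)$.

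The $C^1$ estimate follows from \eqref{eq:comp} and Cauchy's estimates. Also, $\Theta_l^{-1}(\gamma)$ lies within $O(|r_l|)$ of $z_l$, and therefore in $Q$. So all late iterates of $\gamma$ lie in single pieces of depth $n_l-n_0$. This proves the first property.

For general $u$, fix $l$ with $\sum_{k\ge l}e_k\le\delta$. As $i\to\infty$, we have $\hat z_l\to z_l$ and, by \eqref{eq:rhat}, $\hat r_l\to r_l$, uniformly in $u$. By \eqref{eq:comp}, the given point is therefore pulled back to $z_l+r_l((0,t)+O(\delta))$ at level $n_l$. Apply the Lipschitz map $\mathcal H_l$ to obtain the second property.
\end{proof}

\begin{theorem}\label{thm:smooth}
If $\omega(z)<1/2$, then $W^s(z)$ is a curve at $z$. The set $\{\omega\ge1/2\}$ has Hausdorff dimension zero.
\end{theorem}

\begin{proof}
The hypothesis and the conclusion are both invariant under $F$. So we may assume that the forward orbit of $z$ avoids $\tau$. Choose $\omega'$ with $\omega(z)<\omega'<1/2$. By \eqref{eq:omega}, $\lambda^{n_i}\le b^{-\omega'T_i}$ for large $i$. With $r_0=1$, this gives
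\[
|r_i|\le C^i\,b^{T_i}\lambda^{2n_i}\le C^i\,b^{(1-2\omega')T_i},\qquad
\varepsilon_{n_i}\lambda^{j_i}\le b^{T_{i+1}/2}\lambda^{n_{i+1}}\le b^{(1/2-\omega')T_{i+1}}.
\]
Since $T_i\ge2^i-1$, the series $\sum e_i$ converges. Pass to a tail to which Proposition \ref{prop:height} applies, and reindex it. We obtain an analytic curve $\gamma$ through $z_0$, inside the stable set of $z_0$ for $F_{n_0}$.

Let $V$ be the open square of radius $|r_0|/2$ about $z_0$, and let $W$ be the component of $W^s(z_0)\cap V$ containing $z_0$. The set $\gamma\cap V$ is an arc. We must show that $W\subset\gamma$.

Let $i$ be large. The map $\Psi^1_{n_i}$ sends the horizontal line through $u_i$ to a graph $y=\varphi(x)$ over $s_{n_i}(J)$. This graph passes through $z_i$, at a definite distance from its ends. Along it, regard $\hat r_i$ as a function of $x$. By Lemma \ref{lem:barrier}, the rectangle $s_{n_i}(J)\times J$ contains a barrier on each side of $z_i$. Let $Z$ be the compact set of points between these two barriers with $|y-\varphi(x)|\le|\hat r_i(x)|$.

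The map $\Theta_i$ is an open embedding near $Z$, so $\Theta_i(Z)$ is a neighborhood of $z_0$ with boundary $\Theta_i(\partial Z)$. The part of this boundary that comes from the barriers misses $W^s(z_0)$. By Proposition \ref{prop:height}, the rest is close to $\gamma(\pm1)$, and so misses $V$. Hence $W\subset\Theta_i(Z)$. By the same proposition, $\Theta_i(Z)$ lies in an arbitrarily small neighborhood of $\gamma$ when $i$ is large. Therefore $W\subset\gamma$. A local diffeomorphism transfers the conclusion from $z_0$ to $z$.

If $\omega(z)\ge1/2$, then $|F^k(z)-\tau|\le b^{k/3}$ for infinitely many $k$. By \eqref{eq:dist}, for each large $k$ this inequality confines $z$ to one piece of depth $\lfloor ck\rfloor$, where $c>0$ is a constant. These pieces have diameters $O(\lambda^{-ck})$, and $\sum_k\lambda^{-ckd}<\infty$ for every $d>0$.
\end{proof}

\section{The Bad Region and the Folding Argument}\label{sec:bad}

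We now send a stable curve so deep into the bad region that it reaches over the top of the arch. This produces a second stable curve which runs along the first one and comes back.

The closest approach of $F_n(\tau_n)$ is $z_i=F_{n+i}(\tau_{n+i})$, with $j_i=1$, $u_i=\tau_{n+i+1}$, and $\kappa_i\asymp1/\varepsilon_{n+i}$. Hence there is a fixed small $r_*>0$ such that Proposition \ref{prop:height} applies with $r_0=r_*$ for all large $n$. Let $\gamma_n$ be the resulting curve through $F_n(\tau_n)$.

\begin{definition}[Stable arc]
A \emph{stable arc} of $F_n$ is an embedding $\alpha:[0,1]\to Q$ such that
\[
F_n^T(\alpha(s))=\Phi_n^k(\gamma_{n+k}(t_1s))
\]
for some integers $T,k\ge0$ and some $t_1\in(0,1]$.
\end{definition}

A stable arc starts at a point of $\cO_n$, and the diameters of its iterates tend to $0$. Its initial subarcs, linearly reparametrized, are again stable arcs. The key statement of this chapter is the following.

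\begin{proposition}[Folding argument]\label{prop:fold}
Let $\alpha$ be a stable arc of $F$ in $\operatorname{int}Q$, and let $\delta_0>0$. There is a nonempty open set $U\subset\cO$, within distance $\delta_0$ of $\alpha(0)$, with the following property. Every point of a dense subset of $U$ is the initial point of a stable arc $\tilde\alpha$ in $\operatorname{int}Q$ such that $|\tilde\alpha-\alpha\circ\pi|\le\delta_0$ for some two-pass map $\pi$.
\end{proposition}

The proof uses two lemmas. The first supplies long stable arcs, and the second bends them.

\subsection{Long stable arcs}

\begin{lemma}\label{lem:exit}
Fix $k\ge0$ and let $n$ be large. If $z\in\cO_n$ and $F_n^T(z)=F_n^{2^k}(\tau_n)$ for some $T\ge1$, then $z$ is the initial point of a stable arc of $F_n$ that ends on $\partial Q$.
\end{lemma}

\begin{proof}
The point $\gamma_{n+k}(1)$ is within $r_*/100+o(1)$ of $(\sigma,1+r_*)$. Since $g'(1)=-\lambda$, the value of $|w|$ at this point is bounded below independently of $n$. As $n\to\infty$, we have $w\circ\Phi_n^k\to\sigma^{2k}w$ by \eqref{eq:v}, and $w\to0$ uniformly on $F_n(Q)$.

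So, for large $n$, the arc $\Phi_n^k(\gamma_{n+k}([0,1]))$ ends outside $F_n(Q)$, and hence outside the closed disk $F_n^T(Q)$. It starts at $F_n^{2^k}(\tau_n)=F_n^T(z)$, which is interior to that disk. Stop the arc when it first meets the boundary $F_n^T(\partial Q)$, and pull it back by $F_n^T$.
\end{proof}

With $k=0$, the lemma applies to the whole backward orbit of $\tau_n$, which is dense in $\cO_n$.

\subsection{One fold of prescribed size}

In the next lemma, a vertical line is pulled back to a curve whose height is a quadratic function of the original height. The leading coefficient $-\theta$ is prescribed, and it may be arbitrarily small.

\begin{lemma}\label{lem:fold}
Let $\delta>0$ be small. There is $\overline K$ such that, for all large $n$ and all real $\theta$ with $0<|\theta|\le2$, there are integers $1\le K\le\overline K$ and $m\ge1$ for which $P=F_n^{-K-1}\circ\Phi_n^m$ has the following properties.
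\begin{enumerate}
\item If $\zeta\in Q$ and $|1+\theta w(\zeta)|\le1+\eta/2$, then $P(\zeta)$ is defined, lies in $\operatorname{int}Q$, and
\[
P(\zeta)=\Psi_n^1(u)+\theta\,(\xi,\ w(\zeta)+\xi')
\]
for some $u\in Q$ and reals $\xi,\xi'$ with $|u-\tau_{n+1}|,|\xi|,|\xi'|\le\delta$.
\item $\lambda^{-2m}\asymp\theta\,\varepsilon_n^{K+1}$, with constants depending on $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\ge1$, put
\[
\theta_j=-\sigma^{2m}\varepsilon_n^{-j}\,D(j-1)/v'(c_{1-j}).
\]
Fix a large $q$ and a small $\mathcal V$, both depending on $\delta$. Apply Lemma \ref{lem:phase} with $B=1/\varepsilon_n$ and $A=-\theta\varepsilon_nv'(\sigma)$. Since $K\equiv-2\bmod2^q$, the point $c_{-K}$ is close to $c_2=\sigma$. So $\theta_{K+1}/\theta$ is as close to $1$ as we wish. This gives the second property, and $m\to\infty$ as $n\to\infty$. Also $\theta_j\asymp\theta\varepsilon_n^{K+1-j}$ for $1\le j\le K+1$. Below, $o(1)$ refers to $n\to\infty$, uniformly in $\theta$ and $\zeta$.

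Let $\zeta=(x,y)$ and $\hat\zeta=F_{n+m}(y,0)=(\hat x,y)$. The backward orbit of $\Phi_n^m(\hat\zeta)$ follows the attractor. Indeed, for $0\le j\le K+1$,
\[
(\hat Y_{1-j},\hat Y_{-j}):=F_n^{-j}\Phi_n^m(\hat\zeta)=F_n^{2^m-j}\Phi_n^m(y,0)
\]
lies in the piece of depth $m$ and index $-j$. So $\hat Y_{-j}=c_{-j}+o(1)$. Since $-K-1\equiv1\bmod2^q$, we have $P(\hat\zeta)=\Psi_n^1(u)$ with $u\in\Phi_{n+1}^{q-1}(Q)$. Thus $|u-\tau_{n+1}|\le\delta$.

We construct the backward orbit $(Y_{1-j},Y_{-j})$ of $\Phi_n^m(\zeta)$ by induction, and put $\Delta_j=Y_j-\hat Y_j$. We have $\Delta_0=0$. By \eqref{eq:scale} and $v(\hat x)=y^2+o(1)$,
\[
\Delta_1=\sigma^{2m}(w(\zeta)+o(1))/v'(1).
\]
We claim that
\begin{equation}\label{eq:delta}
\Delta_{-j}=\theta_j\,(w(\zeta)+o(1))\qquad(1\le j\le K+1).
\end{equation}
Let $0\le j\le K$, and suppose that the orbit has been constructed down to $Y_{-j}$. Then $\Delta_{-j}=O(\varepsilon_n)$. By the mean value theorem and \eqref{eq:jac}, the equation $h_n(Y_{-j},Y_{-j-1})=Y_{1-j}$ reads
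\[
\Delta_{1-j}=A_j\Delta_{-j}-B_j\Delta_{-j-1},\qquad
A_j=g'(c_{-j})+o(1),\qquad B_j=\varepsilon_n\Bigl(\frac{v'(c_{-j})}{v'(c_{1-j})}+o(1)\Bigr).
\]
These estimates are uniform in the unknown $Y_{-j-1}\in J$.

For $j=0$, the equation gives $\Delta_{-1}=-\Delta_1/B_0$. For $j\ge1$, it gives $\Delta_{-j-1}=(A_j\Delta_{-j}-\Delta_{1-j})/B_j$, where $\Delta_{1-j}=O(\varepsilon_n\theta_j)$. In both cases this is \eqref{eq:delta} for $j+1$.

A solution exists by the intermediate value theorem, because the predicted value of $Y_{-j-1}$ lies well inside $J$. For $j<K$, that value is $c_{-j-1}+o(1)$. For $j=K$, it is close to $1+\theta w(\zeta)$.

Finally, $P(\zeta)-P(\hat\zeta)=(\Delta_{-K},\Delta_{-K-1})$. So the first property follows from \eqref{eq:delta}.
\end{proof}

\subsection{Proof of the folding argument}

We compose two folds. One of them places a turning point at the far end of $\alpha$. The other places a turning point at its initial point. Because of the latter, it does not matter whether the new arc leaves its initial point upward or downward.

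\begin{proof}[Proof of Proposition \ref{prop:fold}]
Write $F^T(\alpha(s))=\Phi_0^n(\gamma_n(t_1s))$. The map $F^{-T}\circ\Phi_0^n$ is defined and continuous near $\gamma_n([0,t_1])$. So it is enough to approximate $\gamma_n(t_1\pi(s))$ at level $n$ with an error $O(\delta)$, where $\delta$ is small. The constants in $O(\delta)$ will not depend on $\delta$ or on the level $N$ chosen next.

Let $N$ be large depending on $\delta$. Let $r=r_{N-n}$ be the height at level $N$ along the closest approach of $F_n(\tau_n)$, and let $\Theta=\Theta_{N-n}$. Lemma \ref{lem:fold} gives
\begin{align*}
P_1&=F_N^{-K_1-1}\circ\Phi_N^{m_1}&&\text{at level $N$, with }\theta=t_1r,\\
P_2&=F_{N'}^{-K_2-1}\circ\Phi_{N'}^{m_2}&&\text{at level $N'=N+m_1$, with }\theta=2 .
\end{align*}
Put $N''=N'+m_2$ and $R=[1-2\delta,1+2\delta]\times[-1,1]$.

Let $(x,y)\in R$. Since $v(1)=0$, we have $w(x,y)=-y^2+O(\delta)$. So $P_2(x,y)$ is defined and equals $(\sigma,1-2y^2)+O(\delta)$. Since $v(\sigma)=1$,
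\[
w(P_2(x,y))=1-(1-2y^2)^2+O(\delta)=4y^2(1-y^2)+O(\delta).
\]
As $r$ is small, $P_1$ is defined on all of $Q$. We obtain
\[
P_1P_2(x,y)=\Psi_N^1(u)+r\,\bigl(O(\delta),\ 4t_1y^2(1-y^2)+O(\delta)\bigr),\qquad |u-\tau_{N+1}|\le\delta .
\]
By Proposition \ref{prop:height}, $\hat r_{N-n}(u)=r(1+O(\delta))$, and
\begin{equation}\label{eq:quartic}
\Theta P_1P_2(x,y)=\gamma_n\bigl(4t_1y^2(1-y^2)\bigr)+O(\delta)\qquad\text{on }R .
\end{equation}

The map $\Xi=F^{-T}\Phi_0^n\Theta P_1P_2$ equals $F^{-\tilde T}\circ\Phi_0^{N''}$ for some $\tilde T$. Therefore it sends stable arcs of $F_{N''}$ in $R$ to stable arcs of $F$. It also sends
\[
U'=\{z'\in\cO_{N''}:|z'-(1,0)|<\delta\}
\]
homeomorphically onto a nonempty open set $U\subset\cO$. By \eqref{eq:quartic}, $U$ is close to $\alpha(0)$.

By Lemma \ref{lem:exit}, every point in a dense subset of $U'$ starts a stable arc $\alpha'(s)=(x(s),y(s))$ that reaches $\partial Q$. By Lemma \ref{lem:barrier}, there are barriers in $[1-2\delta,1-\delta]\times J$ and $[1+\delta,1+2\delta]\times J$. The arc cannot cross them, so it reaches $|y|=1$. Stop it there for the first time and reparametrize it. Then $\alpha'$ lies in $R$.

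The function $\pi_0=4y(s)^2(1-y(s)^2)$ takes values in $[0,1]$. It starts below $4\delta^2$, attains the value $1$, and ends at $0$. Hence
\[
\pi=\max(0,\pi_0-4\delta^2)/(1-4\delta^2)
\]
is two-pass, and $|\pi-\pi_0|\le4\delta^2$. By \eqref{eq:quartic}, the arc $\tilde\alpha=\Xi\circ\alpha'$ is within $\delta_0$ of $\alpha\circ\pi$ when $\delta$ is small enough.
\end{proof}

\subsection{Existence of indecomposable stable sets}

\begin{theorem}\label{thm:wild}
For $z$ in a residual subset of $\cO$, every neighborhood of $z$ contains an indecomposable continuum $X$ with $z\in X\subset W^s(z)$.
\end{theorem}

\begin{proof}
Fix $d>0$. Let $\mathcal E_d$ be the set of $z\in\cO$ for which there is such a continuum of diameter less than $d$. It suffices to show that each $\mathcal E_d$ is residual, and then to intersect over $d=1,1/2,1/3,\dots$

We use the Banach--Mazur game. Two players alternately choose nonempty open sets $U_1\supset V_1\supset U_2\supset V_2\supset\cdots$ in $\cO$. If the second player has a strategy that forces $\bigcap V_i\subset\mathcal E_d$, then $\mathcal E_d$ is residual \cite{Ox}.

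Given $U_1$, choose a stable arc $\alpha_1$ in $\operatorname{int}Q$ with $\alpha_1(0)\in U_1$ and $\diam\alpha_1<d/2$. This is possible because backward orbits in $\cO$ are dense.

Suppose that stable arcs $\alpha_1,\dots,\alpha_i$ and two-pass maps $\pi_1,\dots,\pi_{i-1}$ have been chosen, with $\alpha_i(0)\in U_i$. Choose $\delta_i<d/8$ that satisfies the conditions of Lemma \ref{lem:cont} and the following two conditions.
\begin{enumerate}
\item The points of $\cO$ within $\delta_i$ of $\alpha_i(0)$ belong to $U_i$.
\item The closed $2\delta_i$-neighborhood of $\alpha_i$ lies in $Q$, and some iterate of $F$ maps it into a single piece of depth $i$.
\end{enumerate}
The second condition can be met because the iterates of $\alpha_i$ converge uniformly to $\cO$, and $\cO$ lies in the interior of the pieces.

Let $V_i$ be the open set given by Proposition \ref{prop:fold} for $\alpha_i$ and $\delta_i$. Whatever $U_{i+1}\subset V_i$ is chosen, the proposition provides a stable arc $\alpha_{i+1}$ starting in $U_{i+1}$ and a two-pass map $\pi_i$ with $|\alpha_{i+1}-\alpha_i\circ\pi_i|\le\delta_i$.

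If $z\in\bigcap V_i$, then $z=\lim\alpha_i(0)$. Lemma \ref{lem:cont} gives an indecomposable continuum $X\ni z$ of diameter less than $d$. By the second condition, $\diam F^k(X)=O(\lambda^{-i})$ for all large $k$, for every $i$. Therefore $X\subset W^s(z)$ and $z\in\mathcal E_d$.
\end{proof}

\subsection{*Optimality of the exponent}

The folds above occur at the threshold of Theorem \ref{thm:smooth}. Running the construction without an opponent completes the proof of Theorem B.

\begin{proposition}
There is $z\in\cO$ with $\omega(z)=1/2$ at which $W^s(z)$ is not a curve.
\end{proposition}

\begin{proof}
Start from $\alpha_1=\Phi_0^n\circ\gamma_n|_{[0,1]}$ for a large $n$. Put $d=|\alpha_1(1)-\alpha_1(0)|$ and take $\delta_1\le d/20$. Construct $\alpha_i$, $X$, and $z=\lim\alpha_i(0)$ as in Theorem \ref{thm:wild}, with one change. In each application of Proposition \ref{prop:fold}, start the arc $\alpha'$ at $F_{N''}^{2^k}(\tau_{N''})$, where $k=k(\delta)$ is so large that this point belongs to $U'$. Lemma \ref{lem:exit} allows this, with $k+1$ in place of $k$. In each round, take $N$ larger than all the levels used before.

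\emph{The exponent.} In a given round, $\alpha_{i+1}(0)$ and $\alpha_i(0)$ lie in the same piece of depth $N+1$. So the closest approach of $z$ is the concatenation of the rounds. In one round it makes steps with $j=1$ up to level $N$. It then reaches level $N'$ at the time
\[
T'=T+2^N-2^n+(K_1+1)2^N,
\]
and level $N''+k$ at the time $T''=T'+(K_2+1)2^{N'}$. All other steps in the round have $j$ bounded in terms of $\delta$. They do not contribute to \eqref{eq:omega} if $N$ is chosen large enough.

We have $|r|\ge C^{-N}b^{2^N}$. So the second property in Lemma \ref{lem:fold} gives
\[
2N'\log\lambda\le T'\log(1/b)+O(N),\qquad 2(N''+k)\log\lambda\le T''\log(1/b)+O(N).
\]
The constants depend on $\delta$ and on the earlier rounds, but not on $N$. Since $T''>T'\ge2^N$, we get $\omega(z)\le1/2$ from \eqref{eq:omega} when the levels $N$ grow fast enough.

\emph{The stable set.} Suppose that $W^s(z)$ contains an arc $\Gamma$ with $z$ in its interior. We may assume that $\diam\Gamma<d/2$. Consider the $i$-th round, with its map $\Xi$.

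The arc $\alpha_i$ contains a point within $2\delta_1$ of $\alpha_1(1)$. Write it as $\alpha_i(4y_*^2(1-y_*^2))$ with $0<y_*\le1/\sqrt2$. We have $y_*>\delta$, since this point is far from $\alpha_i(0)$. Let $Z$ be the part of $R$ between the two barriers with $|y|\le y_*$.

Then $\Xi(Z)$ is a neighborhood of $z$. By \eqref{eq:quartic}, it lies within $\delta_i$ of $\alpha_i$, and the images of the top and the bottom of $Z$ are farther than $d/2$ from $z$. So $\Gamma$ misses the boundary of $\Xi(Z)$, and $\Gamma\subset\Xi(Z)$. Thus $\Gamma$ lies within $3\delta_i$ of $X$ for every $i$, that is, $\Gamma\subset X$. This contradicts the last assertion of Lemma \ref{lem:cont}.

Hence $W^s(z)$ is not a curve at $z$, and Theorem \ref{thm:smooth} forces $\omega(z)=1/2$.
\end{proof}

\end{document}
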